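\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\Ccal{{\mathcal C}}
\def\Mcal{{\mathcal M}}
\def\Rcal{{\mathcal R}}
\def\Rt{\widetilde{\mathcal R}}
\def\gr{{\rm gr}}
\def\bd{{\rm bd}}
\def\ev{{\rm ev}}
\def\rk{\operatorname{rk}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Families in which the Picard number never jumps]
{Families over the rationals in which the Picard number never jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
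We show that for every $d\geq 5$ there are non-isotrivial families of surfaces of degree $d$ in $\PP^3$, parametrized by the projective line and defined over $\QQ$, in which every smooth complex member has Picard number one. We also construct for every $g\geq 3$ a complete curve over $\QQ$ in $\Mcal_g$ along which no Jacobian has extra endomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

In a family of smooth projective varieties the Picard number jumps on a countable union of proper subvarieties of the base. For surfaces of degree $d\geq 5$ in $\PP^3$ this is the Noether-Lefschetz locus. It is dense, but its components have codimension at least two, so a very general complex curve in the parameter space misses it. Over a countable field this reasoning gives nothing. Even the existence of one algebraic point outside the locus is a theorem, due to Terasoma \cite{Te} and for arbitrary families to Andr\'e \cite{An}; Maulik and Poonen \cite{M-P} gave a $p$-adic proof. For a curve defined over a number field one has to control all of its algebraic points at once. The Zilber-Pink conjecture predicts that a curve with large monodromy meets the locus in a finite set, but for these surfaces we know of no published example over a number field, cf.\ \cite{B-K-U}.

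We prove that there are curves over $\QQ$ which miss the locus altogether. More precisely, for every $d\geq 5$ and infinitely many $M$, a positive proportion of the integral forms of bidegree $(M,d)$ on $\PP^1\times\PP^3$ define a family all of whose smooth complex members have Picard number one (Theorem \ref{surfaces}). In the same way we find for every $g\geq 3$ a complete curve over $\QQ$ in the moduli space of curves of genus $g$ along which every Jacobian has endomorphism ring $\ZZ$ (Theorem \ref{jacobians}). Neither statement holds for $d=4$ or $g=2$.

The proof uses a single prime $p$ and compares the Hodge filtration with Frobenius. After fixing notation we measure the distance from a divisor class of a fibre in characteristic $p$ to the Hodge filtration of a lift. We show that on a suitable curve this distance can be small only on finitely many closed discs. This step is modelled on the work of Raynaud \cite{Ra}, Coleman \cite{Co} and Buium \cite{Bu} on torsion points. We then move the curve away from the remaining classes. We apply this first to complete families and then to surfaces in $\PP^3$, and we end by comparing the results with a conjecture of de Jong.

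\section{Ordinary Points and Good Directions}

Let $p$ be an odd prime, $k=\overline{\FF}_p$, $W=W(k)$ and $K=W[1/p]$, with Frobenius $\sigma$. The valuation $v$ on $\CC_p$ is normalized by $v(p)=1$. The valuation of a vector or matrix is the minimum of the valuations of its entries.

Let $X\to S$ be smooth and proper, where $S$ is smooth over $\ZZ_p$ or $W$, or is the spectrum of a power series ring over $W$. We always assume that the Hodge cohomology sheaves are locally free and that the Hodge-to-de Rham spectral sequence degenerates. We fix a direct summand
$$
H\subset H^2_{\rm dR}(X/S)
$$
cut out by an algebraic correspondence with coefficients in $\ZZ_{(p)}$. A geometric point of $S$ of characteristic $0$ is called {\sl exceptional} if the class of some divisor on the fibre has non-zero projection to $H$.

The bundle $H$ carries the Gauss-Manin connection $\nabla$ and the Hodge filtration $H=F^0\supset F^1\supset F^2$, with graded pieces $\gr^i$. A tangent vector $w$ of $S$ gives Kodaira-Spencer maps $\theta_w:\gr^i\to\gr^{i-1}$. We shall use the following condition at a geometric point of $S$.
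\begin{itemize}
\item[(R)] For $i=1,2$ and every non-zero $b\in\gr^i$ the linear map $w\mapsto\theta_w(b)$ has rank at least $2$.
\end{itemize}
The locus where (R) fails is closed.

In characteristic $p$ we also have the conjugate filtration $G_0\subset G_1\subset G_2=H$. Here $G_0$ is spanned by the image of Frobenius, and $G_0\to\gr^0$ gives the Hasse-Witt map, cf.\ \cite[\S 2]{G-K}. A point is {\sl ordinary} if $H=G_i\oplus F^{i+1}$ there for $i=0,1$. Then
$$
E^i:=F^i\cap G_i
$$
maps isomorphically to both $\gr^i$ and $G_i/G_{i-1}$, and we identify it with $\gr^i$. The inverse Cartier operator becomes a $p$-linear operator $\Phi_i$ on $E^i$ whose linearization is bijective. Its fixed vectors are called {\sl logarithmic}. Over an algebraically closed field every $\Phi_i$-stable subspace is spanned by logarithmic vectors. The non-zero logarithmic vectors form a finite \'etale cover of the ordinary locus.

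By Mazur's theorem \cite{Ma}, at an ordinary point with values in a perfect field $L$ the crystal attached to $H$ splits over $W(L)$ as
\begin{equation}\label{split}
H^{(0)}\oplus H^{(1)}\oplus H^{(2)}.
\end{equation}
The crystalline Frobenius $\Phi$ is $p^i$ times a bijection on $H^{(i)}$, and $(H^{(i)},p^{-i}\Phi)$ reduces to $(E^i,\Phi_i)$.

\begin{definition}
A tangent vector $w$ at an ordinary geometric point is {\sl good} if
\begin{itemize}
\item[i)] $\theta_w(b)\neq 0$ for all non-zero logarithmic $b\in E^2$;
\item[ii)] $\theta_w(b)\wedge\Phi_0(\theta_w(b))\neq 0$ for all non-zero logarithmic $b\in E^1$.
\end{itemize}
\end{definition}

\begin{lemma}\label{good}
Being good is an open condition. At an ordinary point satisfying {\rm (R)} the vectors that are not good form a finite union of proper linear subspaces, whose number is bounded in terms of $p$ and $\rk H$.
\end{lemma}
\begin{proof}
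Openness holds because the logarithmic vectors form a finite cover. Condition ii) fails for $b$ exactly when $\theta_w(b)$ lies on one of the finitely many lines spanned by a logarithmic vector of $E^0$. By (R) each such line gives a proper subspace of vectors $w$, and so does each $b$ in condition i).
\end{proof}

\section{Divisor Classes on a Residue Disc}\label{discs}

Suppose that the base is $W[[z_1,\ldots,z_n]]$. Let $\DD$ be the open unit polydisc and $X_0$ the closed fibre. Every element of the summand of $H^2_{\rm cris}(X_0/W)\otimes K$ defined by $H$ extends uniquely to a horizontal analytic section of $H$ on $\DD$. We let $T$ be the $\QQ_p$-span of the sections that come from projections of divisor classes of $X_0$. For every lift of Frobenius to the base we have
$$
\nabla\xi=0,\qquad \Phi\xi=p\xi\qquad(\xi\in T).
$$
In particular $\dim T\leq\rk H$, and a non-zero $\xi\in T$ vanishes nowhere. If the family descends to a power series ring over some $W(\FF_q)$, then the coefficients of the elements of $T$ lie in a finite extension of $\QQ_p$, because the N\'eron-Severi group of $X_0$ is generated by divisors defined over a finite field.

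We choose a basis of $H$ adapted to $F^1$ and write $f_\xi$ for the image of $\xi$ in $H/F^1$. This is a vector of analytic functions on $\DD$.

A line bundle on the fibre over a point $y\in\DD(\overline K)$ specializes to $X_0$. By Berthelot and Ogus \cite{B-O}, see also \cite[\S 4]{M-P}, its de Rham class is the value at $y$ of the horizontal extension of the crystalline class of this specialization. Therefore
\begin{equation}\label{BO}
y\ \hbox{exceptional}\quad\Longrightarrow\quad f_\xi(y)=0\ \hbox{ for some non-zero }\xi\in T.
\end{equation}

\begin{definition}
For non-zero $\xi\in T$ and $y\in\DD(\CC_p)$ we put
$$
\delta(\xi,y)=v(f_\xi(y))-v(\xi(y))\in[0,\infty].
$$
\end{definition}

\begin{lemma}\label{taylor}
If $f_\xi(y)=0$ and $y'\equiv y\pmod{p^2}$, then $\delta(\xi,y')\geq 2$.
\end{lemma}
\begin{proof}
As $\xi$ is horizontal we have $\partial^I\xi=M_I\xi$ for matrices $M_I$ over $W[[z]]$. Moreover $v((y'-y)^I/I!)\geq 2$ for $I\neq 0$. So Taylor's formula gives $\xi(y')=U\xi(y)$ with $U\equiv 1\pmod{p^2}$.
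\end{proof}

\begin{lemma}\label{codim}
For non-zero $\xi\in T$ the zero set of $f_\xi$ has codimension at least $2$ in any open subset of $\DD$ on which {\rm (R)} holds.
\end{lemma}
\begin{proof}
Let $Z$ be a component of codimension $\leq 1$, and let $i\in\{1,2\}$ be maximal such that $\xi$ lies in $F^i$ along $Z$. At a general smooth point of $Z$ the image $b$ of $\xi$ in $\gr^i$ is non-zero. Since $\xi$ is horizontal, $\theta_w(b)=0$ for all $w$ tangent to $Z$. This contradicts (R).
\end{proof}

If $x$ is a $k$-point of a smooth scheme mapping to $S$, we write $T_x$ for the space $T$ of its completed local ring over $W$. It depends only on the fibre at $x$.

\section{Ordinary Discs}

\begin{proposition}\label{ordinary}
Let $\Gamma$ be a smooth curve over $W$ with a morphism to $S$. Suppose that $\Gamma_k$ is irreducible and has a good tangent vector. Then for all but finitely many $x\in\Gamma(k)$ we have $\delta(\xi,y)\leq 1$ for all non-zero $\xi\in T_x$ and all $y$ in the residue disc of $x$.
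\end{proposition}
\begin{proof}
After removing finitely many points of $\Gamma_k$ we may assume that there is an \'etale coordinate $t$ and that $\partial_t$ is good everywhere. We lift Frobenius to the $p$-adic completion by $\sigma(t)=t^p$. Since $\Phi(F^1)\subset pH$, the operator $\Phi/p$ induces a $p$-linear map $\Phi':F^1\to H$ in characteristic $p$.

Let $Y\to\Gamma_k$ be the finite \'etale cover of non-zero logarithmic vectors $\bar b\in E^1$. On $Y$ we have the sections
$$
\bar\eta=\theta_{\partial_t}(\bar b)\in E^0,\qquad \bar u=\Phi'(\bar b)-\bar b\in H.
$$
By assumption $\bar\eta\wedge\Phi_0\bar\eta$ vanishes nowhere. We first show that $\bar u\wedge\Phi_0\bar\eta$ has only finitely many zeros.

Let $x\in\Gamma(k)$ and put $s=t-[t(x)]$, where the brackets denote the Teichm\"uller lift. Then $\sigma(s)\in sW[[s]]$. Over $W[[s]]$ the conjugate filtration lifts to a filtration $U_0\subset U_1\subset U_2=H$ by sub-$F$-crystals. We have $H=U_0\oplus F^1$, and $U_i/U_{i-1}$ has a horizontal basis on which $\Phi$ acts by $p^i$, see \cite[\S 1]{De1}. We use such a basis to write elements of $U_0$ as column vectors.

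Let $b\in F^1\cap U_1$ be the lift of a primitive $\ZZ_p$-linear combination of the basis of $U_1/U_0$. The reductions of these elements $b$ are the branches of $Y$ above $x$. We have
$$
\nabla b=\eta\,ds,\qquad \Phi b=p(b+u),
$$
with $\eta,u\in U_0$ reducing to $\bar\eta,\bar u$. As $\Phi$ is horizontal we get
\begin{equation}\label{du}
u'=t^{p-1}\sigma(\eta)-\eta.
\end{equation}
Modulo $p$ the vector $\sigma(\eta)$ is $\Phi_0\bar\eta$ and has derivative zero. So the derivative of $\bar u\wedge\Phi_0\bar\eta$ is $-\bar\eta\wedge\Phi_0\bar\eta\neq 0$. Hence $\bar u\wedge\Phi_0\bar\eta$ does not vanish identically on any component of $Y$.

From now on let $x$ be a point above which it has no zero, and let $\xi\in T_x$ be non-zero. The equation $\Phi\xi=p\xi$ shows that $\xi$ lies in $U_1$, and that its image in $U_1/U_0$ is a non-zero $\QQ_p$-linear combination of the basis. After scaling we thus have $\xi=b-\tau$, with $b$ as above and $\tau$ an analytic section of $U_0$ satisfying
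$$
\tau'=\eta,\qquad \sigma(\tau)=p\tau+pu.
$$
It suffices to prove that $v(\tau(s_0))\leq 1$ whenever $\rho:=v(s_0)>0$.

The second equation gives $v(\tau(0))\geq 1$ and $\sigma(\tau(0)/p)\equiv u(0)\pmod p$. By the first we can write
$$
\tau=\tau(0)+\sum_{m\geq 1}c_m\frac{s^m}{m}
$$
with integral vectors $c_m$. By \eqref{du} the entries of $\bar\eta\,ds$ are fixed by the Cartier operator, so $c_{pm}\equiv\sigma(c_m)\pmod p$. The non-vanishing of the two wedge products now says that the pairs
$$
(c_{p^j},\,c_{p^{j+1}})\quad(j\geq 0)\qquad\hbox{and}\qquad(\tau(0)/p,\,c_1)
$$
are linearly independent modulo $p$.

If $\rho\geq 1$, the terms with $m\geq 2$ have valuation $\geq 2$, while $\tau(0)+c_1s_0$ has valuation $1$. So $v(\tau(s_0))=1$.

If $\rho<1$, the minimum of $m\rho-v(m)$ over $m\geq 1$ is at most $\rho$. It is attained only at one power of $p$ or at two consecutive powers of $p$. The corresponding terms cannot cancel, so $v(\tau(s_0))\leq\rho<1$.
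\end{proof}

\section{The Boundary of a Disc}\label{boundary}

In this section the base is $W[[t]]$, with $\sigma(t)=t^p$. We assume that the generic point of ${\rm Spec}\,k[[t]]$ is ordinary and that $\partial_t$ is good there. Nothing is assumed about the closed point.

For $r>0$ let $\Rt^r$ be the ring of series
$$
f=\sum_{\alpha\in\ZZ[1/p]}a_\alpha t^\alpha\qquad(a_\alpha\in K)
$$
such that, for every $0<\rho\leq r$, only finitely many of the numbers $v(a_\alpha)+\alpha\rho$ lie below any given bound. Their minimum $v_\rho(f)$ is a valuation, and it is a concave function of $\rho$. The map $\sigma:\Rt^{pr}\to\Rt^r$ is bijective, and $v_\rho(\sigma f)=v_{p\rho}(f)$.

We call $f$ {\sl bounded} if $v_0(f):=\inf v(a_\alpha)>-\infty$. This holds as soon as $v_\rho(f)$ is bounded below along a sequence $\rho\to 0$, and then $v_\rho(f)$ tends to $v_0(f)$.

The union $\Rt$ of the rings $\Rt^r$ is the Robba ring of the completed perfection $L$ of $k((t))$. It is a B\'ezout domain, and its units are the non-zero bounded elements \cite[\S 4.2]{K-L}. The field $\Rt^{\bd}$ of bounded elements embeds in $W(L)[1/p]$ by $t\mapsto[t]$, and $v_0$ becomes the $p$-adic valuation. The series with integral exponents form the usual Robba ring $\Rcal$, with its subfield $\Rcal^{\bd}$.

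We write elements of $H$ as pairs of column vectors, so that $F^1$ is given by the vanishing of the first one. The matrix of $\Phi$ then has the form
$$
\begin{pmatrix}A&pB\\ C&pD\end{pmatrix}
$$
with $A,B,C,D$ matrices over $W[[t]]$. The reduction of $A$ is the Hasse-Witt matrix, so $\det A\not\equiv 0\pmod p$. We can therefore fix $r$ such that $A$ is invertible over $\Rt^r$ and $v_\rho(A^{-1})\geq-1/4$ for $\rho\leq r$.

The next lemma constructs one step of the reverse filtration of de Jong \cite{dJ}.

\begin{lemma}\label{psi}
There is a matrix $\Psi$ over $\Rt^{pr}$ such that $A_\Psi:=A-\Psi C$ is invertible over $\Rt^r$,
$$
v_\rho(\Psi)\geq 3/4,\qquad v_\rho(A_\Psi^{-1})\geq-1/4\qquad(0<\rho\leq r),
$$
and $\sigma(\Psi)=pA_\Psi^{-1}(\Psi D-B)$.
\end{lemma}
\begin{proof}
The matrices $\Psi$ over $\Rt^r$ with $\inf_{\rho\leq r}v_\rho(\Psi)\geq 3/4$ form a complete metric space. For such $\Psi$ the geometric series shows that $A_\Psi$ is invertible, with the stated bound. The map
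$$
\Psi\mapsto\sigma^{-1}\bigl(pA_\Psi^{-1}(\Psi D-B)\bigr)
$$
preserves this space and raises the valuation of a difference by at least $1-1/4-1/4$. So it has a fixed point, and this is defined over $\Rt^{pr}$.
\end{proof}

For $\xi=(x,y)\in T$ we put $z=\pi(\xi):=x-\Psi y$. The equation $\Phi\xi=p\xi$ becomes
\begin{equation}\label{zy}
pz=A_\Psi\,\sigma(z),\qquad y=CA_\Psi^{-1}z+D'\sigma(y),
\end{equation}
where $D'=D+C\sigma(\Psi)/p$ satisfies $v_\rho(D')\geq-1/4$ for $\rho\leq r$.

\begin{lemma}\label{direction}
If the entries of $z$ do not generate the unit ideal of $\Rt$, then $z=ge$ with $g\in\Rt$ and $e$ a vector over $\Rt^{\bd}$.
\end{lemma}
\begin{proof}
We may assume that $z\neq 0$. By the B\'ezout property $z=ge$, where the entries of $e$ generate the unit ideal and $g$ is not a unit. The entries of $A_\Psi\sigma(e)$ also generate the unit ideal. So \eqref{zy} gives
$$
\sigma(g)=cg,\qquad e=(c/p)A_\Psi\,\sigma(e)
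$$
for a unit $c$. For small $\rho$ both $v_\rho(c)$ and $-v_\rho(c)$ are concave. Hence $v_\rho(c)=m+a\rho$ with $m=v_0(c)\in\ZZ$, and
$$
v_\rho(g)=v_{p\rho}(g)-m-a\rho,\qquad v_\rho(e)\geq v_{p\rho}(e)+m-1+a\rho.
$$
Let $\rho$ run through a sequence $\rho_0/p^n$. If $m\leq 0$, the first relation makes $g$ bounded, hence a unit. So $m\geq 1$, and the second relation makes $e$ bounded.
\end{proof}

The descent from $\Rt$ to $\Rcal$ in the following proof is of the kind used in \cite{dJ} and \cite[\S 3.5]{Ke}.

\begin{lemma}\label{unit}
For every non-zero $\xi\in T$ the entries of $\pi(\xi)$ generate the unit ideal of $\Rt$.
\end{lemma}
\begin{proof}
Suppose that they do not, and let $e$ be as in Lemma \ref{direction}. Write $\xi=\sum f_in_i$ with $f_i\in\Rcal$ and $n_i\in H\otimes\Rcal^{\bd}$, using as few terms as possible. Then the $f_i$ are linearly independent over $\Rcal^{\bd}$. Let $N\neq 0$ be the span of the $n_i$.

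A linear form on $H\otimes\Rcal^{\bd}$ kills $\xi$ if and only if it kills $N$. As $\xi$ is horizontal, it follows that $N$ is stable under $\nabla$. The equation $p\xi=\sum\sigma(f_i)\Phi(n_i)$ shows that $N$ is contained in the span of the $\Phi(n_i)$. By comparing dimensions it equals this span, so $N$ is stable under $\Phi$.

The $f_i$ remain linearly independent over $\Rt^{\bd}$, as one sees by separating a relation according to the classes of the exponents modulo $\ZZ$. If $\lambda$ is a linear form over $\Rt^{\bd}$ with $\lambda(e)=0$, then $\sum f_i\lambda(\pi n_i)=0$, so all $\lambda(\pi n_i)$ vanish. This proves that
\begin{equation}\label{line}
\pi(N)\subset\Rt^{\bd}e.
\end{equation}

The elements of $N$ with $v_0\geq 0$ reduce to a $\nabla$-stable subspace $\bar N$ of $H\otimes k((t))$, of the same dimension as $N$. Over $W(L)[1/p]$ the isocrystal $N$ is the sum of its intersections with the three slope spaces of \eqref{split}. Hence
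$$
\bar N\otimes L=N^0\oplus N^1\oplus N^2,
$$
with $N^i\subset E^i$ stable under $\Phi_i$. The $N^i$ are the graded pieces of the Hodge filtration on $\bar N\otimes L$, so $\theta=\theta_{\partial_t}$ maps $N^i$ to $N^{i-1}$.

Modulo $p$ the map $\pi$ is the projection onto $H/F^1$. So $\pi$ is injective on $H^{(0)}$, and \eqref{line} gives $\dim N^0\leq 1$. Now extend scalars to an algebraic closure of $L$. For a logarithmic $b\in N^1$ both $\theta(b)$ and $\Phi_0\theta(b)$ lie in $N^0$. Since $\partial_t$ is good this forces $b=0$, so $N^1=0$. Then $\theta$ kills $N^2$, and so $N^2=0$ as well.

Thus $N$ has dimension one and slope zero. We have $\xi=fn$, $\nabla n=an\,dt$ and $\Phi n=cn$, with $a,c\in\Rcal^{\bd}$ and $v_0(c)=0$. The equation $f'=-af$ shows that $f$ has no zero on an annulus on which $a$ is analytic. So $f$ is a unit, hence bounded. But $pf=c\,\sigma(f)$ then gives $1+v_0(f)=v_0(f)$, a contradiction.
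\end{proof}

\begin{proposition}\label{annulus}
There is an $\epsilon>0$ such that $\delta(\xi,t_0)<1$ for all non-zero $\xi\in T$ and all $t_0\in\CC_p$ with $0<v(t_0)<\epsilon$.
\end{proposition}
\begin{proof}
Suppose that $\delta(\xi,t_0)\geq 1$ and that $\rho=v(t_0)\leq r$. A compatible system of $p$-power roots of $t_0$ allows us to evaluate series at $t_0$. For $p^i\rho\leq r'$ we get ring homomorphisms
$$
\ev_i:\Rt^{r'}\to\CC_p,\qquad f\mapsto(\sigma^if)(t_0),
$$
with $v(\ev_if)\geq v_{p^i\rho}(f)$. Put $z_i=\ev_i(z)$ and $y_i=\ev_i(y)$. Our assumption gives $y_0\neq 0$ and $v(z_0)\geq v(y_0)+3/4$.

Suppose that $y_i\neq 0$, $v(z_i)\geq v(y_i)+3/4$ and $p^i\rho\leq r$. The first equation of \eqref{zy} gives $v(z_{i+1})\geq v(z_i)+3/4$. In the second one the term $\ev_i(CA_\Psi^{-1})z_i$ has larger valuation than $y_i$. Therefore
$$
v(y_i)=v(\ev_i(D')y_{i+1})\geq v(y_{i+1})-1/4.
$$
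By induction we find
\begin{equation}\label{growth}
v(z_n)\geq v(y_n)+n/2\qquad\hbox{if }p^n\rho\leq r.
\end{equation}

If the proposition is false, there are pairs $(\xi_j,t_j)$ with $\delta(\xi_j,t_j)\geq 1$ and $v(t_j)\to 0$. The unit sphere of $T$ for a fixed norm is compact, so we may assume that $\xi_j$ converges to some $\xi\neq 0$. By Lemma \ref{unit} there is a row vector $\lambda$ over some $\Rt^{r'}$, with $r'\leq r$, such that $\lambda\cdot\pi(\xi)=1$.

For large $j$ choose $n_j$ with $p^{n_j}v(t_j)\in[r'/p,r']$; then $n_j\to\infty$. For a fixed $f\in\Rt^{r'}$ the function $v_\rho(f)$ is bounded below on this interval. We apply this to the coordinates of a basis of $T$ and of its image under $\pi$, and form $\ev_{n_j}$ with respect to $t_j$. Then \eqref{growth} shows that $\ev_{n_j}(\pi\xi_j)\to 0$, and we also have $\ev_{n_j}(\pi(\xi-\xi_j))\to 0$. As $\ev_{n_j}(\lambda)$ stays bounded, this contradicts $\lambda\cdot\pi(\xi)=1$.
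\end{proof}

\section{Moving the Curve}

Let $\Lambda$ and $P$ be smooth over $\ZZ_p$, let $\Ccal\to\Lambda$ be a smooth proper family of curves, and let $\mu:\Ccal\to P$ be a morphism. We fix $\gamma_0\in\Lambda(\ZZ_p)$ and put
$$
\Gamma=\Ccal_{\gamma_0},\qquad\Omega=\{\gamma\in\Lambda(\ZZ_p):\gamma\equiv\gamma_0\bmod p^2\}.
$$
The set $\Omega$ is a ball in a $\QQ_p$-manifold.

Let $\gamma\in\Omega$ and $y\in\Ccal_\gamma(\overline\QQ_p)$. Let $\lambda$ be a non-zero cotangent vector of $P$ at $\mu(y)$ whose pull-back to $\Ccal_\gamma$ vanishes. Then $\mu^*\lambda$ comes from $\Lambda$, and it defines a $\QQ_p$-linear map
\begin{equation}\label{normal}
T_\gamma\Omega\longrightarrow\overline\QQ_p.
\end{equation}

\begin{definition}
The {\sl mobility} $m(x)$ of $x\in\Gamma(k)$ is the least rank over $\QQ_p$ of the maps \eqref{normal}, taken over all $\gamma$, $y$ and $\lambda$ with $y$ reducing to $x$.
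\end{definition}

In our examples the mobility grows with the degree of $x$ over $\FF_p$, whereas $\dim T_x$ stays bounded. Points of large residue degree play a similar role in the method of Lawrence and Venkatesh \cite{L-V}.

\begin{lemma}\label{sard}
Let $U$ be an open subset of a polydisc, with an \'etale map $\iota$ to the generic fibre of $P$. Let $h_1,\ldots,h_l$ be analytic functions on $U$ that depend polynomially on a parameter $\xi\in\QQ_p^r$. Suppose that all this is defined over a finite extension of $\QQ_p$, and that for every $\xi$ the common zero set $Y_\xi$ has codimension at least $2$. Let $x\in\Gamma(k)$ with $m(x)>r$. Then, for all $\gamma\in\Omega$ outside a set of measure zero, no $\overline\QQ_p$-point of $\Ccal_\gamma$ reducing to $x$ is mapped into $\bigcup_\xi\iota(Y_\xi)$.
\end{lemma}
\begin{proof}
Let $z\in Y_\xi$. Some iterated partial derivative $g_1$ of one of the $h_i$ vanishes at $z$ and has non-zero differential there. By the hypothesis on the codimension, some $h_j$ does not vanish identically on the smooth germ $g_1=0$. The tangent bundle of this germ is spanned by the vector fields
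$$
(\partial_ag_1)\partial_b-(\partial_bg_1)\partial_a.
$$
So a suitable iterated derivative $g_2$ of $h_j$ along these fields gives
\begin{equation}\label{pair}
g_1(z)=g_2(z)=0,\qquad(dg_1\wedge dg_2)(z)\neq 0.
\end{equation}
All derivatives here are taken with $\xi$ fixed. Only countably many pairs $(g_1,g_2)$ of functions of $(\xi,z)$ arise in this way, and $\QQ_p$ has only countably many finite extensions. We may therefore fix such a pair, and a finite extension over which the points are taken.

The quadruples $(\xi,\gamma,y,z)$ with $y\in\Ccal_\gamma$ reducing to $x$, $\mu(y)=\iota(z)$ and \eqref{pair} form a locally closed analytic subset of a $\QQ_p$-manifold. Removing singular loci successively, we write it as a countable union of submanifolds. By Sard's theorem for $\QQ_p$-analytic maps it suffices to show that the projection from such a submanifold to $\Omega$ is nowhere submersive.

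At a given point choose a non-zero linear combination $\lambda$ of $dg_1$ and $dg_2$ whose pull-back to $\Ccal_\gamma$ vanishes. Let $(\dot\xi,\dot\gamma,\dot y,\dot z)$ be a tangent vector. The image of $\dot\gamma$ under \eqref{normal} is $\lambda(\dot z)$. Differentiating $g_1=g_2=0$ shows that this is a $\QQ_p$-linear function of $\dot\xi$. If every $\dot\gamma$ occurred, \eqref{normal} would have rank at most $r$, contrary to $m(x)>r$.
\end{proof}

\begin{proposition}\label{criterion}
Suppose that $P=S$ and that {\rm (R)} holds at all points of characteristic $0$. Suppose that $\Gamma_k$ is irreducible and has a good tangent vector, and that $m(x)\geq\dim T_x$ for all $x\in\Gamma(k)$. Then there is a closed set $Z\subset\Omega$ of measure zero such that $\Ccal_\gamma$ has no exceptional $\overline\QQ_p$-point for $\gamma\notin Z$.
\end{proposition}
\begin{proof}
Choose coordinates $a$ on $\Lambda$ centred at $\gamma_0$. At each $x\in\Gamma(k)$ complete them to coordinates $(t,a)$ on $\Ccal$, defined over a finite unramified extension of $\ZZ_p$.

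Let $(t_0,a)$ be an exceptional point in the residue disc of $x$, with $a\in\Omega$. By \eqref{BO} and Lemma \ref{taylor} there is a non-zero $\xi\in T_x$ with $f_\xi(t_0,a)=0$ and $\delta(\xi,(t_0,0))\geq 2$. By Proposition \ref{ordinary} the point $x$ lies in a finite set $\Sigma$. By Proposition \ref{annulus} we have $v(t_0)\geq\epsilon$ for some rational $\epsilon>0$. Both $\Sigma$ and $\epsilon$ are independent of $a$.

For $x\in\Sigma$ let $Z_x$ be the set of $a\in\Omega$ such that, for some non-zero $\xi\in T_x$, the vector $f_\xi(\,\cdot\,,a)$ has a zero on the closed disc $v(t)\geq\epsilon$. It has no zero there exactly when its entries generate the unit ideal of the affinoid algebra of that disc, and this is an open condition on $(\xi,a)$. The unit sphere of $T_x$ is compact, so $Z_x$ is closed.

If there is a zero, then there is one over $\overline\QQ_p$, since the coefficients lie in a finite extension of $\QQ_p$. We apply Lemma \ref{sard} to the entries of $f_\xi$ on the residue polydisc of $S$ at $\mu(x)$, letting $\xi$ run through the affine charts of $\PP(T_x)$. Its hypothesis holds by Lemma \ref{codim}, and $r=\dim T_x-1<m(x)$. So $Z_x$ has measure zero. We take $Z=\bigcup_{x\in\Sigma}Z_x$.
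\end{proof}

Since $\overline\QQ_p$ and $\CC$ are isomorphic fields, a curve over $\QQ$ without exceptional $\overline\QQ_p$-points has no exceptional complex points.

\section{Complete Families}

\begin{theorem}\label{complete}
Let $S$ be a smooth geometrically irreducible variety over $\QQ$ of dimension $n\geq 2$, which is open in a projective variety $\bar S$ with complement of codimension at least $2$. Let $X\to S$ be smooth and projective, and let $H\subset H^2_{\rm dR}(X/S)$ be a summand cut out by an algebraic correspondence over $\QQ$. Suppose that {\rm (R)} holds everywhere on $S$, and that for infinitely many $p$ the generic point of $S$ modulo $p$ is ordinary. Then $S$ contains a smooth, complete, geometrically irreducible curve over $\QQ$ without exceptional complex points.
\end{theorem}
\begin{proof}
We spread out and take one of these primes $p$ sufficiently large. Then the standing assumptions of Section 2 hold over $\ZZ_p$, and (R) and the hypotheses on $S\subset\bar S$ hold modulo $p$. By Lemma \ref{good} there is an ordinary closed point $z$ of $S_{\FF_p}$, of degree at least $\rk H$, with a good tangent vector $w$ defined over its residue field.

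We use Poonen's Bertini theorem \cite[Thm.\ 1.2]{Po}. Given a smooth quasi-projective variety over $\FF_p$ and a finite subscheme of the ambient projective space, it provides forms of every large degree which have a prescribed restriction to the finite subscheme and cut out a smooth divisor away from it. We apply it $n-1$ times to find forms $h_1,\ldots,h_{n-1}$ of degrees at least $\rk H$, with the following prescriptions.
\begin{itemize}
\item[i)] The $h_i$ vanish at $z$, and their differentials there form a basis of the annihilator of $w$.
\item[ii)] The form $h_1$ vanishes at no closed point of degree less than $\rk H$.
\item[iii)] The form $h_i$ is non-zero at a chosen point of each component of the intersection of $\bar S-S$ with the previous hypersurfaces.
\end{itemize}
These forms cut out a smooth complete curve in $S_{\FF_p}$. It is geometrically connected, being the intersection of a geometrically irreducible projective variety of dimension $n$ with $n-1$ hypersurfaces.

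Let $\Lambda$ be the open subset of the affine space of tuples of forms of these degrees over $\ZZ_p$ on which the intersection with $\bar S$ is a smooth curve contained in $S$. Let $\gamma_0$ lift our tuple. In affine coordinates a cotangent vector $\lambda$ as in \eqref{normal} has the form $\sum\lambda_i\,dh_i$, and \eqref{normal} is the map
$$
(\dot h_i)\mapsto-\sum\lambda_i\dot h_i(y).
$$
The $\FF_p$-span of the values at $x$ of the polynomials of degree $\leq j$ grows strictly with $j$ until it fills the residue field of $x$. By ii) and the choice of degrees, the rank of \eqref{normal} is therefore at least $\rk H$. So $m(x)\geq\dim T_x$ for all $x$.

By Proposition \ref{criterion} a non-empty open subset of $\Omega$ gives curves without exceptional points. It contains tuples with coefficients in $\ZZ$.
\end{proof}

\begin{theorem}\label{jacobians}
For every $g\geq 3$ there is a non-isotrivial smooth family of curves of genus $g$ over a complete curve, all defined over $\QQ$, such that the Jacobian of every complex fibre has endomorphism ring $\ZZ$.
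\end{theorem}
\begin{proof}
Let $S$ be the fine moduli space of curves of genus $g$ with a symplectic isomorphism $J[3]\cong(\ZZ/3\ZZ)^g\times\mu_3^g$, where $J$ is the Jacobian. It is smooth and geometrically irreducible over $\QQ$. Let $\bar S$ be the normalization in $S$ of the Satake compactification of $\Mcal_g$. Its boundary has codimension at least $2$, because $g\geq 3$. The generic curve is ordinary in every characteristic \cite{Ko}.

We take $X=J\times J$. The polarization identifies the K\"unneth component $H^1\otimes H^1$ with ${\rm End}(H^1)$, and we let $H$ be its trace zero part. A non-scalar endomorphism of a Jacobian makes the corresponding point exceptional. So by Theorem \ref{complete} it remains to check (R).

Let $V$ be the space of regular differentials on a curve in characteristic $0$. Then $\gr^2={\rm Hom}(V^\vee,V)$ and $\gr^0={\rm Hom}(V,V^\vee)$, while $\gr^1$ consists of the pairs $(M,N)\in{\rm End}(V)\oplus{\rm End}(V^\vee)$ of total trace zero. The map $\theta_w$ is the commutator with the Kodaira-Spencer matrix in ${\rm Hom}(V,V^\vee)$. The Schiffer variations give the matrices $cc^t$, where $c$ runs through the cone over the image of the canonical map. This cone is irreducible and spans $V^\vee$.

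Let $Q\in\gr^2$ be non-zero. For general $c$ the matrix $cc^tQ$ is non-zero and its image is spanned by $c$. So these matrices do not lie on one line.

Now let $(M,N)\in\gr^1$, and suppose that all the matrices
$$
c\,(c^tM)-(Nc)\,c^t
$$
are multiples of one matrix $B$. Assume first that they are non-zero for general $c$. If $B$ has rank $2$, then $c$ lies in the image of $B$. If $B$ has rank $1$, then $c$ lies in the image of $B$ or of $B^t$. Both are impossible since $g\geq 3$. So all these matrices vanish, and every $c$ is an eigenvector of $M^t$ and of $N$ with the same eigenvalue. As the cone is irreducible and spans, $M$ and $N$ are the same scalar. The trace condition makes this scalar zero.
\end{proof}

\section{Surfaces in Projective Space}

Let $d\geq 5$ and let $\PP^N$ be the space of surfaces of degree $d$ in $\PP^3$. Let $S\subset\PP^N$ be the locus of smooth surfaces and $H$ their primitive cohomology. A smooth surface is exceptional exactly when its Picard number is greater than one.

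Let $P\supset S$ be the open set of surfaces that are smooth apart from at most one ordinary double point. The complement of $P$ in $\PP^N$ has codimension $2$. The divisor $\Delta=P-S$ is smooth, and its tangent space at a nodal surface consists of the forms that vanish at the node.

\begin{lemma}\label{green}
Condition {\rm (R)} holds on $S$ in characteristic $0$.
\end{lemma}
\begin{proof}
This is Green's argument \cite{Gr}. The spaces $\gr^2$ and $\gr^1$ are the parts of degree $d-4$ and $2d-4$ of the Jacobian ring, and up to non-zero constants $\theta$ is multiplication. Suppose that $b$ is annihilated by a space of forms of degree $d$ of codimension at most $1$. The annihilator contains the Jacobian ideal, so we may assume that this space has no base points. By \cite{Gr} it then generates all forms of degree $\geq d+1$. The socle has degree $4d-8$, and $2d-4\geq d+1$. So Macaulay duality gives $b=0$.
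\end{proof}

\begin{lemma}\label{two}
For infinitely many $p$ there is a smooth surface $Q_0=0$ of degree $d$ over $\FF_p$ whose geometric Picard number is at most $2$.
\end{lemma}
\begin{proof}
The geometric monodromy group of $H$ is Zariski dense in the orthogonal group \cite[4.4]{De2}. By Hilbert irreducibility there is a smooth surface over $\QQ$ whose Galois image on $H^2_{\rm prim}(\QQ_\ell(1))$ contains this monodromy group, see \cite{Te} and \cite[10.6]{Se}.

The Frobenius eigenvalues have degree at most $\rk H$ over $\QQ$. So those that are roots of unity have order dividing a fixed integer $n$. The orthogonal transformations whose $n$-th power has the eigenvalue $1$ with multiplicity at most one form a non-empty Zariski open set, stable under conjugation. By Chebotarev's theorem it contains the Frobenius elements of infinitely many primes. For these primes the primitive N\'eron-Severi group of the reduction has rank at most one.
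\end{proof}

We fix such a prime $p\nmid 2d$. We take it so large that (R) and the above statements on $P$ and $\Delta$ hold modulo $p$. We also require that the minimal resolutions of the surfaces in $\Delta(k)$ have no Hodge cohomology in odd total degree, as is the case in characteristic $0$. By a theorem of Illusie \cite{Il} the generic point of $S_k$ is ordinary.

Let $n_0\geq\rk H$ be an integer such that $p^{n_0}$ exceeds the degree of the discriminant of forms of degree $d$.

\begin{lemma}\label{curve}
For infinitely many $M$ there is a morphism $\varphi:\PP^1\to P$ of degree $M$ over $\FF_p$ which is transversal to $\Delta$, has a good tangent vector, and sends all points of degree less than $n_0$ to $Q_0$.
\end{lemma}
\begin{proof}
Choose non-conjugate $x',x''\in k$ of degree at least $n_0$ which generate sufficiently large fields. By the Chinese remainder theorem there is a form $\psi(t)$ of degree $d$ with coefficients in $\FF_p[t]$ such that:
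\begin{itemize}
\item[i)] $\psi(x)=0$ for all $x\in k$ of degree less than $n_0$;
\item[ii)] $\psi'(x'')$ is a good tangent vector at the smooth ordinary surface $\psi(x'')+Q_0$;
\item[iii)] $Q_0$ and $\psi(x')$ span a line contained in $P$, and $\psi'(x')$ vanishes at none of the nodes of its singular members.
\end{itemize}
For ii) we have used Lemma \ref{good}.

The pairs $(t,\lambda)$ for which $\psi(t)+\lambda Q_0$ has discriminant zero form a plane curve. It is finite over the $t$-line, since $Q_0$ is smooth. Call a point of this curve bad if the corresponding form does not define a point of $P$, or if $\psi'(t)$ vanishes at its node. The bad points form a closed set defined over $\FF_p$. Every component of the curve meets the fibre over $x'$, and by iii) this fibre has no bad point. So there are only finitely many bad points.

Let $q(t)$ be the product of the minimal polynomials of $x''$ and of the elements of degree less than $n_0$. For $c\in\FF_p[t]$ put
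$$
\lambda(t)=1+(q(t)c(t))^p,\qquad\varphi(t)=\psi(t)+\lambda(t)Q_0.
$$
Then $\varphi'=\psi'$. At the zeros of $q$ the surface $\varphi(t)$ is smooth. At any other closed point $\lambda(t)$ can be given an arbitrary value in the residue field, and this field has more elements than there are bad values. So we can choose $c$, of arbitrarily large degree, such that the graph of $\lambda$ contains no bad point. When $\deg\lambda>\deg\psi$ we also have $\varphi(\infty)=Q_0$.
\end{proof}

We next describe the residue polydisc of a point of $\Delta(k)$. Choose coordinates $z_1,\ldots,z_N$ on $P$ such that $\Delta$ is given by $z_1=0$, and put $z_1=s^2$. Over $W[[s,z_2,\ldots,z_N]]$ the universal surface has, \'etale locally at the node, an equation
$$
x_1x_2=x_3^2-(us)^2
$$
with $u$ a unit of the base. Blowing up the ideal $(x_1,x_3-us)$ gives Atiyah's simultaneous resolution. This is a smooth proper algebraic space over the base, and it descends to a power series ring over some $W(\FF_q)$. It agrees with the original family where $s\neq 0$, and with its minimal resolution where $s=0$.

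By our choice of $p$ the standing assumptions on Hodge cohomology hold for this family. Crystalline cohomology can be computed on the \'etale site, and the closed fibre and its infinitesimal neighbourhoods are schemes. So Sections \ref{discs} and \ref{boundary} apply.

The exceptional curve of the closed fibre gives an element $e\in T$ with $e^2=-2$. We write $T=\QQ_pe\oplus T'$ with $T'=e^\perp$. We identify $H/F^1$ with the dual of the space of regular $2$-forms, that is, of forms of degree $d-4$.

\begin{lemma}\label{node}
We have $f_e=s\nu$ for an analytic vector $\nu$ which vanishes nowhere on $s=0$. For non-zero $\xi'\in T'$ the product $f_{\xi'}\wedge\nu$ does not vanish identically on $s=0$.
\end{lemma}
\begin{proof}
Along $s=0$ the section $e$ is the class of a curve, so $f_e$ is divisible by $s$. There the value of $\nu$ on a $2$-form $\omega$ is $\langle e,\nabla_{\partial_s}\omega\rangle$. This depends only on the first order deformation, so it may be computed over $\CC$. In the complex family $e$ continues to a vanishing cycle. The period over this cycle of the $2$-form attached to a form $Q$ of degree $d-4$ is
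$$
c\,s\,Q(o)+O(s^2),
$$
where $o$ is the node and $c\neq 0$ is independent of $Q$. So on $s=0$ the vector $\nu$ is a non-zero multiple of evaluation at the node.

Suppose that $f_{\xi'}\wedge\nu$ vanishes on $s=0$. Then along $\Delta$ the horizontal section $\xi'$ is orthogonal to all $2$-forms that vanish at the node. Take a $\overline\QQ_p$-point of $\Delta$ in the polydisc, with node $o$, and restrict to the family of surfaces with node at $o$.

Their resolutions form a dense open subset of a very ample linear system on the blow-up of $\PP^3$ at $o$. The vanishing cohomology of this system is the orthogonal complement of $e$ in $H$. By Lefschetz theory its monodromy is absolutely irreducible \cite[\S 3.2]{Vo}.

As $d\geq 5$, there is a non-zero form of degree $d-4$ that vanishes at $o$. It gives a non-zero algebraic section $\omega$ of the vanishing cohomology on an open part of the system. By irreducibility the iterated covariant derivatives of $\omega$ span the vanishing cohomology generically. They are all orthogonal to $\xi'$, so $\xi'=0$.
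\end{proof}

\begin{theorem}\label{surfaces}
Let $d\geq 5$. For infinitely many $M$, a positive proportion of the integral forms of bidegree $(M,d)$ on $\PP^1\times\PP^3$, ordered by height, define a generically smooth, non-isotrivial family of surfaces in which every smooth complex member has Picard number one.
\end{theorem}
\begin{proof}
Take $\varphi$ as in Lemma \ref{curve}, with $M\geq n_0$. Let $\Lambda$ be the open subset of the affine space of forms of bidegree $(M,d)$ over $\ZZ_p$ that define a morphism $\PP^1\to P$. Put $\Ccal=\PP^1\times\Lambda$, and let $\gamma_0$ lift $\varphi$. Every $\gamma\in\Omega$ gives a generically smooth family. It is non-isotrivial, because its Kodaira-Spencer map is non-zero modulo $p$.

Consider a point with affine coordinate $t$ that reduces to $x$. For a form $Q$ of degree $d$, the map \eqref{normal} sends $t^jQ$ to $t^j\lambda(Q)$. So
$$
m(x)\geq\min(M+1,\deg x),
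$$
and the same holds at infinity. If $\deg x<n_0$, then $\dim T_x\leq 1$ by the choice of $Q_0$. Otherwise $\dim T_x\leq\rk H\leq n_0$. Thus $m(x)\geq\dim T_x$ for all $x$, where above $\Delta$ the space $T_x$ refers to the resolved family.

The proof of Proposition \ref{criterion} now gives a closed subset of $\Omega$ of measure zero, outside of which there is no exceptional point reducing to any $x$ with $\varphi(x)\in S$. It remains to treat the finitely many $x$ with $\varphi(x)\in\Delta$.

By transversality we can use $(z_1,a)$ as coordinates on $\Ccal$ at such a point, and $(s,a)$ on the double cover. The vector $\partial_s$ is good at the generic point of ${\rm Spec}\,k[[s]]$. Let $(s_0,a)$ give a smooth exceptional member, so that $s_0\neq 0$. By \eqref{BO} we have $f_\xi(s_0,a)=0$ for some non-zero $\xi=ce+\xi'$. By Lemma \ref{taylor} and Proposition \ref{annulus} we have $v(s_0)\geq\epsilon$, for a rational $\epsilon>0$ independent of $a$. If $\xi'=0$, then $\nu$ vanishes at $(s_0,a)$. Otherwise $f_{\xi'}\wedge\nu$ vanishes there.

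Accordingly, let $Z_x$ be the set of $a\in\Omega$ for which there is an $s_0$ with $v(s_0)\geq\epsilon$, possibly $s_0=0$, such that the following two conditions hold at $(s_0,a)$:
\begin{itemize}
\item[i)] $f_\xi=0$ for some non-zero $\xi\in T$;
\item[ii)] $\nu=0$, or $f_{\xi'}\wedge\nu=0$ for some non-zero $\xi'\in T'$.
\end{itemize}
This set is closed, by the compactness of the unit spheres of $T$ and $T'$, as in the proof of Proposition \ref{criterion}. We may again take $s_0\in\overline\QQ_p$.

If $s_0\neq 0$ we use i). The double cover is \'etale over $P$ away from $s=0$, so by Lemmas \ref{codim} and \ref{sard} these $a$ form a set of measure zero.

If $s_0=0$ we use ii). By Lemma \ref{node} the curve then meets one of the sets
$$
z_1=0,\qquad(f_{\xi'}\wedge\nu)(0,z_2,\ldots,z_N)=0,
$$
and these have codimension at least $2$ in the residue polydisc of $P$. So Lemma \ref{sard} applies again.

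Hence $Z_x$ has measure zero, and all forms in a non-empty open subset of $\Omega$ have the required property. Such a subset contains a full congruence class modulo a power of $p$, and therefore a positive proportion of the integral forms.
\end{proof}

\section{Relation with a Conjecture of de Jong}

De Jong conjectured that a Lefschetz pencil of surfaces of degree $d\geq 5$ has only finitely many smooth members of Picard number greater than one. Baldi, Klingler and Ullmo \cite{B-K-U} explain that this is a case of the Zilber-Pink conjecture for isolated points, which their geometric results do not reach. The same finiteness is expected for any one-parameter family with the same algebraic monodromy group. Theorem \ref{surfaces} verifies it, with the empty set, for a positive proportion of the families of degree $M$ over $\QQ$. It does not prove the conjecture for a family given in advance. The bound on $d$ is sharp, since in a non-isotrivial family of quartics the jumps are dense, cf.\ \cite[\S 5.3]{Vo}.

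The earlier results that we know restrict either the points or the family. Those of \cite{Te}, \cite{An} and \cite{M-P}, and recently that of Baldi, Binyamini and Urbanik \cite{B-B-U}, produce generic algebraic points. Cadoret and Tamagawa \cite{C-T} obtain finiteness for points of bounded degree on a curve. Pila and Scanlon \cite{P-S} treat sufficiently transcendental subvarieties. For Shimura varieties there is much work on finiteness, see the survey \cite{Daw} and the solution for curves in the Siegel threefold in \cite{OAI}. It does not apply to surfaces of degree $d\geq 5$, whose period domains are not Hermitian symmetric. Closest in method are the papers of Dogra \cite{Do} and of Dogra and Pandit \cite{D-P}, which apply the ideas of Buium and Coleman to unlikely intersections in tori and in a fixed abelian variety.

\begin{question}
i) Can one take $M=1$ in Theorem \ref{surfaces}? ii) The components of the Noether-Lefschetz locus have codimension at least $d-3$. Is there a linear system of dimension $d-4$ over $\QQ$, generically smooth and of maximal variation, all of whose smooth members have Picard number one?
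\end{question}

\end{document}
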